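\documentclass[twoside,10pt]{amsart}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[T1]{fontenc}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\A{\mathbb{A}}
\def\PP{\mathbb{P}}
\def\O{\mathcal{O}}
\def\U{\mathcal{U}}
\def\Q{\mathcal{Q}}
\def\m{\mathfrak{m}}
\def\cc{\mathfrak{c}}
\def\spec#1{\mathrm{Spec}(#1)}

\title{On Embeddings of Affine Spaces in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If $k$ is a field of characteristic zero, and if $4n\geq 7d+6$, then any closed embedding of $\A^d_k$ in $\A^n_k$ becomes linear after a polynomial automorphism of $\A^n_k$. The classical bound $n\geq 2d+2$ can thus be lowered to $n\geq 2d+1$ if $d\geq 2$, and to $n\geq 2d$ if $d\geq 6$.
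\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero. Recall that a closed embedding $\varphi:\A^d\to\A^n$ is called \emph{rectifiable} if there is an automorphism $\theta$ of $\A^n$ such that $\theta\varphi$ is the inclusion of a coordinate subspace. The \emph{embedding problem} asks for which pairs $(d,n)$ every embedding is rectifiable (see \cite{Kraft}). The theorem of Abhyankar--Moh and Suzuki gives a positive answer for a line in a plane (\cite{AM}, \cite{Suzuki}). Some restriction is needed in general, since Shastri's polynomial trefoil $\A^1\to\A^3$ cannot be rectified over $\mathbb R$ (\cite{Shastri}).

In higher dimension, the work of Craighero \cite{Craighero} and Jelonek \cite{Jelonek} shows that every embedding is rectifiable if $n\geq 2d+2$. Kaliman \cite{Kaliman91} and Nori and Srinivas \cite{Srinivas} proved that in this range any two embeddings of a smooth affine variety of dimension $d$ differ by an automorphism of $\A^n$. The number $2d+2$ comes from general position: it ensures that a general projection to $\A^{n-1}$ has no double points. Kaliman later extended the theorem to flexible ambient varieties \cite{Kaliman20}, and reached $n=2d+1$ over $\mathbb C$ by allowing holomorphic automorphisms \cite{Kaliman15}. For polynomial automorphisms in characteristic zero and $d\geq 2$, we know of no improvement on the bound $2d+2$.

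A weaker question is whether the ideal of $\varphi(\A^d)$ is generated by $n-d$ elements. This holds for $n\geq 2d+2$ by a theorem of Mohan Kumar \cite{MK}. Das \cite[\S 3]{Das} proved it for $n=2d+1$ over $\overline{\mathbb F}_p$, and recorded it as open in characteristic zero already for a plane in $\A^5$.

In this article, we solve the embedding problem for $n=2d+1$ and all $d\geq 2$, and in a range below this which grows linearly with $d$ (Theorem \ref{main} in the text).

\begin{thm*}
Let $k$ be a field of characteristic zero. If $4n\geq 7d+6$, then every closed embedding $\A^d_k\to\A^n_k$ is rectifiable.
\end{thm*}

The method has a parallel in the theory of stably free modules. There too general position gives a classical bound, and Fasel, Rao and Swan \cite{FRS}, following Suslin, went below it. Their proof that stably free modules of rank $d-1$ over a smooth affine $d$-fold over an algebraically closed field are free runs as follows:

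\begin{enumerate}[$\bullet$]
\item The module is encoded by a unimodular row, which may be changed by elementary transformations.
\item A Bertini theorem makes all entries but three cut out a smooth threefold. The three remaining entries matter only on this slice.
\item On the slice the set of orbits can be computed. It is a divisible group, so one entry can be made a $(d-1)!$-th power.
\item A row of this special shape is completable, by a theorem of Suslin.
\end{enumerate}

We regard an embedding as a nonlinear unimodular row, that is, as a row of generators of a polynomial ring, and our proof has a similar outline. The slice is now a scheme of double points. With $i=2d+2-n\geq 1$, the steps are these:

\begin{enumerate}[$\bullet$]
\item The embedding is a row $(u,b)$ generating $A=k[t_1,\ldots,t_d]$, where $u$ has $i$ entries. Elements of $k[b]$ may be added to the entries of $u$.
\item A Bertini theorem makes $A$ finite over $k[b]$, with a conductor scheme $C$ contained in a smooth variety of dimension $2i-2$. The entries of $u$ matter only on this slice.
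\item On the slice the set of orbits can be computed. It is a single point if $d\geq 4i-2$. This produces coordinates $(x,y)$ on $\A^d$ such that $u$ may be replaced by $x$ and $k[y]\subset k[b]$.
\item A row of this special shape is rectifiable. Indeed, we may replace $x$ by $x+g(y)$ for any $g$. For a general quadratic $g$, the double points of certain auxiliary projections are proper over the $x$-space. The embedding can then be rectified locally on the $x$-space, and the local solutions patch.
\end{enumerate}

The resemblance to \cite{FRS} lies in the slicing argument, and the computation of Grothendieck--Witt groups made there has no counterpart here. On the slice its place is taken by the theorem of Kaliman, Nori and Srinivas, applied inside the \emph{source} $\A^d$. The substitution $x\mapsto x+g(y)$ plays the role of Nagata's change of variables, which supplies monic polynomials in the solution of Serre's problem.

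The paper is organized as follows. Section \ref{rows} introduces generating rows and proves a patching lemma. Section \ref{double} collects the general position statements. The slice is constructed in Section \ref{slice}, where the row is put in its special shape. Section \ref{twist} deals with the quadratic change of variables and with local rectification. The theorem and some consequences are proved in Section \ref{principal}.

We do not solve the embedding problem for all pairs $(d,n)$. In particular we say nothing about a complex line in $\A^3$. Haefliger's unknotting theorem for spheres \cite{Haefliger} suggests that the theorem might hold for $2n\geq 3d+4$; see Remark \ref{limit}.

\subsection{Conventions}
Rings are commutative with $1$, and $k$ is a field of characteristic zero. The empty scheme has dimension $-\infty$. We identify a row $a\in A^n$ over a $k$-algebra $A$ with a morphism $\spec A\to\A^n$, and we call $a$ \emph{finite} if this morphism is finite. We write $(a,b)$ for the concatenation of two rows, and $0$ for a zero row of the appropriate length.

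A property holds for \emph{general} coefficients if there is a dense open subset of the affine space of coefficients, defined over $k$, such that it holds at every point of this subset with values in an extension field. It then holds for some coefficients in $k$, and also for independent indeterminates.

\section{Generating rows}\label{rows}

\subsection{Preliminaries}

\begin{defin}
Let $S$ be a ring and $A$ an $S$-algebra. A row $a\in A^n$ is \emph{generating} over $S$ if $A=S[a]$. We write $a\sim_S a'$ if $a'=\theta(a)$ for some polynomial automorphism $\theta$ of $\A^n_S$. We omit $S$ when $S=k$.
\end{defin}

A closed embedding $\A^d\to\A^n$ is thus a generating row $\varphi$ of $k[t_1,\ldots,t_d]$, and it is rectifiable if and only if $\varphi\sim(t,0)$. Here $t$ may be replaced by any other system of coordinates, because automorphisms of $\A^d$ extend to $\A^d\times\A^{n-d}$.

For $b,b'\in A^N$ and $1\leq j\leq N$, we define the \emph{mixed row}
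$$m_j(b,b')=(b'_1,\ldots,b'_{j-1},b_{j+1},\ldots,b_N)\in A^{N-1}.$$
The following exchange argument underlies the classical bound (\cite{Kaliman91}, \cite{Srinivas}).

\begin{lem}\label{exchange}
Let $A$ be an $S$-algebra.
\begin{enumerate}[(i)]
\item If the entries of $u'-u$ lie in $S[b]$, then $(u,b)\sim_S(u',b)$.
\item If all the mixed rows $m_j(b,b')$ are generating over $S$, then $b\sim_S b'$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), write $u'-u=P(b)$ and use the automorphism $(U,W)\mapsto(U+P(W),W)$. For (ii), replace $b_j$ by $b'_j$ successively for $j=1,\ldots,N$. At step $j$ the other entries form the row $m_j(b,b')$, so (i) applies.
\end{proof}

\subsection{A patching lemma}
The next lemma combines Quillen's patching argument \cite{Quillen} with the scaling homotopy, as in the work of Bass, Connell and Wright \cite{BCW}. We also use the Quillen--Suslin theorem that finitely generated projective modules over a polynomial ring over a field are free (\cite{Quillen}, \cite{Suslin}).

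\begin{lem}\label{patch}
Let $R$ be a polynomial ring over $k$, let $y=(y_1,\ldots,y_e)$ be variables, and let $b\in R[y]^N$. Suppose that for every maximal ideal $\m$ of $R$ there is $s\in R\setminus\m$ such that $b\sim_{R_s}(y,0)$. Then $b\sim_R(y,0)$.
\end{lem}

\begin{proof}
After a translation of $\A^N_R$, we may assume that $b$ vanishes at $y=0$. Put $b_\tau=\tau^{-1}b(\tau y)\in R[\tau][y]^N$, and let $J$ be the set of $r\in R$ such that
$$b_{\tau+rz}\sim_{R[\tau,z]}b_\tau,$$
where $z$ is a new variable. The substitutions $z\mapsto r'z$ and $\tau\mapsto\tau+r'z$ show that $J$ is an ideal.

Given $\m$, choose $s\notin\m$ and an automorphism $\alpha$ of $\A^N_{R_s}$ with $b=\alpha(y,0)$. Then $\alpha(0)=0$. Hence $\alpha_\tau(W)=\tau^{-1}\alpha(\tau W)$ is an automorphism of $\A^N_{R_s[\tau]}$, with inverse $(\alpha^{-1})_\tau$, and $b_\tau=\alpha_\tau(y,0)$. The automorphism $\alpha_{\tau+z}\alpha_\tau^{-1}$ carries $b_\tau$ to $b_{\tau+z}$. Both it and its inverse are the identity at $z=0$. After the substitution $z\mapsto s^\nu z$ with $\nu$ large, both therefore have coefficients in the subring $R$ of $R_s$. Thus $s^\nu\in J$. It follows that $J=R$, and setting $\tau=0$ and $z=1$ gives $b\sim_R b_0$.

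Now $b_0=yM$ for an $e\times N$ matrix $M$ over $R$. Over each $R_s$, the matrix $M$ consists of the first $e$ rows of the invertible matrix of the linear map $\alpha_0$. So $M$ defines an injection $R^e\to R^N$ with projective cokernel. This cokernel is free, so $M$ can be completed to an invertible matrix, and $b_0\sim_R(y,0)$.
\end{proof}

\section{Double points}\label{double}

\subsection{The scheme of pairs}
For a quasi-projective $k$-scheme $X$, let $H(X)$ be the Hilbert scheme of closed subschemes of length $2$. Let $\U\subset X\times H(X)$ be the universal family, with projection $\pi:\U\to H(X)$. If $X$ is smooth of pure dimension $r$, then $\U$ is the blow-up of $X\times X$ along the diagonal. In that case $\U$ is smooth of dimension $2r$, and $\dim H(X)\leq 2r$.

The sheaf $L=\pi_*\O_\U/\O_{H(X)}$ is a line bundle. A function $f$ on $X$ defines a section $\delta f$ of $L$, which vanishes at $\xi$ exactly when $f$ is constant on the subscheme $\xi$. For a row $a=(a_1,\ldots,a_n)$, we denote by
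$$H(a)\subset H(X)$$
the zero scheme of $\delta a_1,\ldots,\delta a_n$. The value of $a$ on $\xi$ defines a morphism $H(a)\to\A^n$.

A finite morphism whose geometric fibres have length at most $1$ is a closed immersion, by Nakayama's lemma. Hence a row over an affine $k$-algebra is generating if and only if it is finite and $H(a)=\emptyset$.

\subsection{General position}

\begin{lem}\label{general}
Let $X$ be an affine $k$-scheme of finite type, and let $a^1,\ldots,a^m$ be finite rows on $X$, not necessarily distinct. For each $j$, let $f_j$ be a linear combination of the entries of $a^j$, and put $f=(f_1,\ldots,f_m)$. The following hold for general coefficients.
\begin{enumerate}[(i)]
\item If $m\geq\dim X$, then $f$ is finite.
\item If $T\subset H(X)$ is a given locally closed subscheme which meets none of the $H(a^j)$, then $\dim(T\cap H(f))\leq\dim T-m$.
\end{enumerate}
\end{lem}

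\begin{proof}
(i) Let $n_j$ be the length of $a^j$. Replacing $X$ by its image under the finite morphism $(a^1,\ldots,a^m)$, we may assume that $X$ is closed in $\prod\A^{n_j}$. Let $\overline X$ be its closure in $\prod\PP^{n_j}$, and put $\partial X=\overline X\setminus X$. Each $a^j$ is proper, so $\partial X$ lies at infinity in every factor. Since $\dim\partial X<m$, general linear forms $f_j$ have no common zero on $\partial X$.

Consider a point of $X$ over the fraction field of a discrete valuation ring. If it specializes to a point of $\partial X$ where the form $f_j$ is not zero, then the function $f_j$ has a pole there. By the valuative criterion $f$ is proper, hence finite.

(ii) At each point of $T$, the equation $\delta f_j=0$ is a nonzero linear condition on the coefficients of $f_j$. The incidence scheme therefore has codimension $m$ in the product of $T$ with the space of coefficients, and its general fibre has dimension at most $\dim T-m$.
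\end{proof}

We deduce the form of the theorem of Kaliman, Nori and Srinivas that we need.

\begin{prop}\label{stable}
Let $C$ be an affine $k$-scheme which is a closed subscheme of a smooth quasi-projective scheme of pure dimension $r$.
\begin{enumerate}[(i)]
\item If $m\geq 2r+1$, then $m$ general linear combinations of the entries of a generating row of $\O(C)$ form a generating row.
\item If $m\geq 2r+2$, then any two generating rows $a,a'\in\O(C)^m$ satisfy $a\sim a'$.
\end{enumerate}
\end{prop}

\begin{proof}
We have $\dim C\leq r$ and $\dim H(C)\leq 2r$, so (i) follows from Lemma \ref{general}. For general $G,G'\in GL_m(k)$, the same lemma shows that all the rows $m_j(aG,a'G')$ are generating, as they have $m-1\geq 2r+1$ entries. Lemma \ref{exchange} gives $a\sim aG\sim a'G'\sim a'$.
\end{proof}

\section{Reduction to the conductor}\label{slice}

In this section $A=k[t_1,\ldots,t_d]$ with $d\geq 2$, and $X=\spec A$. We fix a generating row $(u,a)$ of $A$, where $u\in A^i$ and $a\in A^N$. We assume that $3d<2N\leq 4d$, and we put $r=2d-N$.

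\subsection{The slice}

\begin{prop}\label{bertini}
There is a finite row $b\in A^N$ with the following properties:
\begin{enumerate}[(i)]
\item $(u,a)\sim(u,b)$ and $\dim H(b)\leq r$.
\item There is an ideal $\cc$ of $A$, contained in $k[b]$, such that $C=\spec{A/\cc}$ is isomorphic to a closed subscheme of a smooth quasi-projective scheme of pure dimension $r$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mu$ be the row of all monomials of degree $1$ or $2$ in the entries of $u$. The row $(a,\mu)$ is generating. Put
$$b=aG+\mu G_1,$$
where $G\in GL_N(k)$ and the matrix $G_1$ are general. Then $(u,a)\sim(u,b)$. By Lemma \ref{general}, the row $b$ is finite and $\dim H(b)\leq r$.

The sections $\delta f$, for $f$ an entry of $(a,\mu)$, generate the line bundle $\pi^*L$ on the smooth scheme $\U$. By Bertini's theorem in characteristic zero \cite{Kleiman}, the zero scheme $\pi^{-1}H(b)$ of $N$ general combinations of them is empty or smooth of pure dimension $r$.

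We claim that the geometric fibres of $b$ have length at most $2$. Otherwise $b$ is constant on a subscheme $\xi$ of length $3$. As $(u,b)$ is generating, $u$ then embeds $\xi$, and so $1$ and the entries of $\mu$ span $\O_\xi$. For a fixed $\xi$ with this last property, the constancy of $b$ on $\xi$ imposes $2N$ independent linear conditions on $(G,G_1)$. Every subscheme of length $3$ lies in a plane. The planes of $\A^d$ depend on $3(d-2)$ parameters, and the subschemes of length $3$ of a plane on $6$ parameters. Thus $\xi$ moves in a family of dimension at most $3d<2N$, which proves the claim for general $(G,G_1)$.

Put $A'=k[b]$ and $M=A/A'$. Let $\cc$ be the annihilator of the finite $A'$-module $M$. It is the conductor of $A'\subset A$, so it is also an ideal of $A$. By the claim, $M\otimes k(\mathfrak p)$ has dimension at most $1$ for each prime $\mathfrak p$ of $A'$. Hence $M$ is locally cyclic, and therefore locally free of rank $1$ over $A'/\cc$. The exact sequence
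$$0\longrightarrow A'/\cc\longrightarrow A/\cc\longrightarrow M\longrightarrow 0$$
shows that $C$ is finite and flat of degree $2$ over $D=\spec{A'/\cc}$.

The closed subscheme $C\subset X\times D$ thus defines a morphism $D\to H(X)$. It factors through $H(b)$, because the entries of $b$ are functions on $D$. We obtain a morphism $C\to\pi^{-1}H(b)$ whose composite with the projection to $X$ is the inclusion of $C$. This morphism is therefore a closed immersion, which proves (ii). (If $\pi^{-1}H(b)$ is empty, then so is $C$, and (ii) is trivial.)
\end{proof}

\subsection{A normal form}

\begin{prop}\label{normal}
Suppose moreover that $d\geq 2r+2$ and $i\leq d$, and let $b$ be as in Proposition \ref{bertini}. Then $A$ has a system of coordinates $(x,y)=(x_1,\ldots,x_i,y_1,\ldots,y_{d-i})$ such that
$$(u,b)\sim(x,b)\quad\text{and}\quad k[y]\subset k[b].$$
\end{prop}

\begin{proof}
The row $(u,b)$ generates $A/\cc$. By Proposition \ref{stable}(i), so does $\lambda=(u,b)\Lambda$ for a general $(i+N)\times d$ matrix $\Lambda$ over $k$. The first $i$ rows of $\Lambda$ are linearly independent. Multiplying $\Lambda$ on the right by an element of $GL_d(k)$, we may therefore assume that
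$$\lambda=(u+b\Lambda',\,b\Lambda'')$$
for matrices $\Lambda'$ and $\Lambda''$ over $k$.

The rows $t$ and $\lambda$ both generate $A/\cc$, and their length is $d\geq 2r+2$. Proposition \ref{stable}(ii) provides an automorphism $\theta$ of $\A^d$ such that $\theta(t)\equiv\lambda$ modulo $\cc$. Put $(x,y)=\theta(t)$. Since $\cc\subset k[b]$, the entries of $x-u$ and of $y$ lie in $k[b]$. We conclude by Lemma \ref{exchange}(i).
\end{proof}

\section{A quadratic change of variables}\label{twist}

In this section $A=k[x_1,\ldots,x_i,y_1,\ldots,y_e]$ with $i,e\geq 1$, and we put $d=i+e$ and $X=\spec A$. Let $\Q\subset k[y]$ be the space of polynomials of degree at most $2$. For any $g\in\Q^i$, the row $(x+g,y)$ is again a system of coordinates.

We shall view an embedding as a family of embeddings of $\A^e$ over the $x$-space. A projection can be an embedding on one fibre and fail to be one over every neighbourhood of that fibre, because its double points may escape to infinity. The next lemma prevents this.

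\begin{lem}\label{proper}
Let $K$ be an extension field of $k$, and let $V\subset H(X_K)$ be the union of the sets $H(f)$ for finitely many finite rows $f$ over $A\otimes_kK$. Suppose that $\dim V\leq 2i$. Then there is $g\in\Q^i$ such that, with $\tilde x=x+g$, the morphism
$$V\cap H(\tilde x)\longrightarrow\A^i_K$$
given by the value of $\tilde x$ is proper.
\end{lem}

\begin{proof}
Let $E=\Q\oplus kx_1\oplus\cdots\oplus kx_i\subset A$. It contains all polynomials of degree at most $1$, so it surjects onto $\O_\xi$ for every subscheme $\xi$ of length $2$. Taking kernels gives a morphism from $H(X)$ to the Grassmannian $\mathrm{Gr}$ of subspaces of codimension $2$ in $E$.

Give $V$ its reduced structure. Let $\overline V$ be the closure of the graph of $V\to\mathrm{Gr}_K$ in $H(\PP^d_K)\times\mathrm{Gr}_K$. It is proper over $K$ and contains $V$ as a dense open subset. Hence $\partial V=\overline V\setminus V$ has dimension less than $2i$. For a geometric point $w$ of $\overline V$, let $E_w$ be the corresponding subspace of codimension $2$.

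Call $g$ \emph{bad at} $w$ if $x_l+g_l\in E_w$ for all $l=1,\ldots,i$. If $\Q$ surjects onto $E/E_w$, the bad $g$ form an affine subspace of codimension $2i$. If it does not, then some $x_l$ lies outside $\Q+E_w$, because $\Q$ and the $x_l$ span $E$; in this case no $g$ is bad at $w$. The $g$ which are bad at some point of $\partial V$ therefore lie in a proper closed subset of the affine space $\Q^i\otimes_kK$. Since $k$ is infinite, we can choose $g\in\Q^i$ outside this subset.

We check the valuative criterion for this $g$. Let $\O\supset K$ be a discrete valuation ring with fraction field $F$. Let $\xi$ be an $F$-point of $V\cap H(\tilde x)$ on which $\tilde x$ has a value $\beta\in\O^i$. It extends to an $\O$-point of $\overline V$, with special point $w$. Since $V\cap H(\tilde x)$ is closed in $V$, it suffices to show that $w\in V$. Suppose that $w\in\partial V$. After a finite extension of $F$, the cycle of $\xi$ is $p+p'$ with $p,p'\in X(F)$, possibly equal.

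If both $p$ and $p'$ were in $X(\O)$, the limit of $\xi$ would be supported in $X$ and $w$ would be in $V$. So one of them is not integral. Now $f(p)=f(p')$ for one of the finite rows $f$, and a point is integral exactly when its image under $f$ is. Hence neither $p$ nor $p'$ is integral. At both points we have $x=\beta-g(y)$, so neither $y(p)$ nor $y(p')$ lies in $\O^e$.

The $k$-linear forms $z$ in $y$ with $z(p)\in\O$ form a proper subspace, and the same holds for $p'$. We can thus choose $z$ such that $z(p)\notin\O$ and $z(p')\notin\O$. The elements
$$\Bigl(1-\frac{z}{z(p)}\Bigr)\Bigl(1-\frac{z}{z(p')}\Bigr)
\quad\text{and}\quad \tilde x_l-\beta_l\quad(1\leq l\leq i)$$
belong to $E\otimes_k\O$ and vanish on $\xi$. For the first one, this is the Cayley--Hamilton theorem for multiplication by $z$ on $\O_\xi$. Their reductions modulo the maximal ideal of $\O$ therefore lie in $E_w$. The first one reduces to $1$. Consequently $\tilde x_l\in E_w$ for all $l$, and $g$ is bad at $w$. This contradicts the choice of $g$.
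\end{proof}

We can now rectify the rows which have the shape obtained in Proposition \ref{normal}.

\begin{prop}\label{special}
Let $N=2e+2$, and suppose that $N\geq d+1$. Let $b\in A^N$ be a finite row such that $(x,b)$ is generating, $k[y]\subset k[b]$, and $\dim H(b)\leq 2i-2$. Then $(x,b)\sim(x,y,0)$.
\end{prop}

\begin{proof}
Put $b'=(x,y,0)\in A^N$. This row is generating, so $H(b')=\emptyset$. Let $G$ and $G'$ be $N\times N$ matrices of independent indeterminates, and let $K=k(G,G')$. Consider the mixed rows
$$f^j=m_j(bG,b'G')\qquad(1\leq j\leq N)$$
over $A\otimes_kK$, and let $V$ be the union of the $H(f^j)$.

Each $f^j$ has $N-1\geq d$ entries, so it is finite by Lemma \ref{general}(i). By Lemma \ref{general}(ii), the part of $V$ outside $H(b)$ has dimension at most $2d-(N-1)=2i-1$. Since $\dim H(b)\leq 2i-2$, we get $\dim V\leq 2i-1$. Choose $g\in\Q^i$ as in Lemma \ref{proper}, and put $\tilde x=x+g$ and $R=k[\tilde x]$. Then $A=R[y]$. The entries of $g$ lie in $k[y]\subset k[b]$, so
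$$(x,b)\sim(\tilde x,b).$$
In particular $(\tilde x,b)$ is generating.

We verify the hypothesis of Lemma \ref{patch}. Let $\m$ be a maximal ideal of $R$, and let $T\subset H(X)$ be the fibre of $H(\tilde x)\to\spec R$ over $\m$. It parametrizes the subschemes of length $2$ of $\A^e_{R/\m}$, so $\dim T=2e=N-2$. It does not meet $H(b)$, because $(\tilde x,b)$ is generating. As $T$ is defined over $k$, Lemma \ref{general}(ii) applies to it and gives $V\cap T_K=\emptyset$.

Write $R_K=R\otimes_kK$. The ideal $\m R_K$ is maximal, since $K$ is purely transcendental over $k$. By properness, the image of $V\cap H(\tilde x)$ in $\spec{R_K}$ is closed, and we have just seen that it does not contain $\m R_K$. Choose $\sigma\in R_K\setminus\m R_K$ vanishing on this image. Over the open set $\sigma\neq 0$, each morphism
$$(\tilde x,f^j):X_K\longrightarrow\A^i_K\times\A^{N-1}_K$$
is finite and is constant on no subscheme of length $2$, so it is a closed immersion. This means that there are an integer $\nu$ and polynomials $P_{jl}$ over $K$ such that
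$$\sigma^\nu y_l=P_{jl}(\tilde x,f^j)\qquad(1\leq j\leq N,\ 1\leq l\leq e).$$

These identities involve finitely many elements of $K$. Specialize $(G,G')$ to a point $(G_0,G'_0)$ of $GL_N(k)\times GL_N(k)$ at which all these elements are defined, and at which $\sigma$ specializes to an element $s\in R\setminus\m$. Both conditions hold on a dense open set. All the mixed rows $m_j(bG_0,b'G'_0)$ then generate $R_s[y]$ over $R_s$. By Lemma \ref{exchange},
$$b\sim_{R_s}bG_0\sim_{R_s}b'G'_0\sim_{R_s}b'=(\tilde x-g(y),y,0)\sim_{R_s}(0,y,0)\sim_{R_s}(y,0).$$

Lemma \ref{patch} now gives $b\sim_R(y,0)$. An automorphism of $\A^N_R$ is an automorphism of $\A^{i+N}_k$ which fixes the first $i$ coordinates. Hence
$$(x,b)\sim(\tilde x,b)\sim(\tilde x,y,0)\sim(x,y,0).\qedhere$$
\end{proof}

\section{The main theorem}\label{principal}

\begin{thm}\label{main}
Let $k$ be a field of characteristic zero. If $4n\geq 7d+6$, then every closed embedding $\A^d_k\to\A^n_k$ is rectifiable.
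\end{thm}

\begin{proof}
Let $\varphi$ be a generating row of length $n$ of $A=k[t_1,\ldots,t_d]$. If $n\geq 2d+2$, then $\varphi\sim(t,0)$ by Proposition \ref{stable}(ii). Suppose that $n\leq 2d+1$, and put
$$i=2d+2-n\geq 1,\qquad e=d-i,\qquad N=n-i,\qquad r=2d-N.$$
Then $N=2e+2$ and $r=2i-2$. The hypothesis $4n\geq 7d+6$ says exactly that
$$d\geq 4i-2=2r+2.$$
It follows that $d\geq 2$, that $e\geq 3i-2\geq 1$, and that $2N=4d+4-4i\geq 3d+2$. In particular $3d<2N\leq 4d$ and $N\geq d+1$.

Write $\varphi=(u,a)$ with $u\in A^i$ and $a\in A^N$. Propositions \ref{bertini} and \ref{normal} give a finite row $b\in A^N$ and coordinates $(x,y)$ such that
$$\varphi\sim(x,b),\qquad k[y]\subset k[b],\qquad \dim H(b)\leq 2i-2.$$
By Proposition \ref{special}, we have $(x,b)\sim(x,y,0)$. Since $(x,y)$ is a system of coordinates, $\varphi$ is rectifiable.
\end{proof}

\begin{rem}\label{limit}
The full strength of the inequality $4n\geq 7d+6$ is used only in Section \ref{slice}. Proposition \ref{special} needs just $N\geq d+1$, that is, $2n\geq 3d+3$. To reach Haefliger's range it would therefore be enough to produce the same normal form there. We have not been able to do this. We also do not claim that the rectifying automorphism is tame, because Lemma \ref{patch} gives no such control.
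\end{rem}

We end with three consequences, in which $k$ is still of characteristic zero. The first lists the cases closest to the classical bound.

\begin{cor}
Let $m\geq -1$ be an integer. If $d\geq 4m+6$, then every closed embedding $\A^d_k\to\A^{2d-m}_k$ is rectifiable. In particular, this holds for $\A^2_k\to\A^5_k$, for $\A^6_k\to\A^{12}_k$, and for $\A^{10}_k\to\A^{19}_k$.
\end{cor}

\begin{proof}
The inequality $4(2d-m)\geq 7d+6$ is equivalent to $d\geq 4m+6$.
\end{proof}

The second answers the question of \cite[\S 3]{Das} in our range, and in a stronger form.

\begin{cor}\label{ideal}
Let $I\subset k[T_1,\ldots,T_n]$ be an ideal whose quotient ring is a polynomial ring in $d$ variables over $k$. If $4n\geq 7d+6$, then $I$ is generated by $n-d$ members of a system of coordinates.
\end{cor}

\begin{proof}
Let $\theta$ rectify the corresponding embedding. The last $n-d$ components of $\theta$ generate $I$.
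\end{proof}

Finally, the Abhyankar--Sathaye problem asks whether a polynomial $f$ in $d+1$ variables is a coordinate whenever its zero scheme is isomorphic to $\A^d$. By Lemma \ref{exchange}(i), such a hypersurface becomes rectifiable after $d$ new variables are adjoined. About three quarters of this number suffice.

\begin{cor}
Let $f\in k[T_0,\ldots,T_d]$ be such that $k[T_0,\ldots,T_d]/(f)$ is a polynomial ring in $d$ variables over $k$. If $4m\geq 3d+2$, then the ideal $(f,W_1,\ldots,W_m)$ of $k[T_0,\ldots,T_d,W_1,\ldots,W_m]$ is generated by $m+1$ members of a system of coordinates.
\end{cor}

\begin{proof}
Apply Corollary \ref{ideal} with $n=d+1+m$.
\end{proof}

\end{document}
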